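\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\Exp}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\title{Packing trees of arbitrary degrees into complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for large $n$, any trees with at most $n$ vertices each and at most $\binom n2$ edges altogether pack into $K_{\lfloor 5n/4\rfloor}$. There is no condition on the degrees, and the host graph cannot be made smaller by a single vertex. For trees of maximum degree at most $\delta n$, the smallest host that always suffices has $(1+\frac29\delta+O(\delta^2))n$ vertices. Both results rest on a rounding lemma for fractional packings. It also shows that stars are asymptotically the hardest trees to pack: if stars of given sizes pack into $K_n$, then any trees of the same sizes pack into $K_{(1+o(1))n}$.
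\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A family of graphs \emph{packs} into a graph $G$ if its members have pairwise edge-disjoint copies in~$G$. Research on packing trees has been guided by two conjectures, due to Gy\'arf\'as (see~\cite{GL}) and Ringel~\cite{Ringel}, respectively.

\begin{conjecture}\label{conj:gyarfas}
If $T_i$ is a tree on $i$ vertices for $i=1,\dots,n$, then $T_1,\dots,T_n$ pack into~$K_n$.
\end{conjecture}

\begin{conjecture}\label{conj:ringel}
If $T$ is a tree with $n$ edges, then $2n+1$ copies of $T$ pack into $K_{2n+1}$.
\end{conjecture}

B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT} approached both through a problem in which the orders of the trees are not prescribed. Let $P(n,\Delta)$ be the least $N$ such that every family of trees with orders at most $n$, maximum degrees at most $\Delta$, and at most $\binom n2$ edges altogether packs into $K_N$. Their main theorem says that $P(n,\Delta)=(1+o(1))n$ for every fixed~$\Delta$. They expected this to remain true up to $\Delta=n/2$, and showed that it fails for $\Delta\ge(\frac12+\eps)n$, see~\cite[Section~9.2]{BHPT}.

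The theorem was extended to other graphs of bounded degree in~\cite{MRS,FLM,KKOT}, and Joos, Kim, K\"uhn and Osthus~\cite{JKKO} proved both conjectures for bounded degrees and large~$n$. Ferber and Samotij~\cite{FS} reached $P(n,\Delta)=(1+o(1))n$ for $\Delta=o(n/\log n)$. Allen, B\"ottcher, Hladk\'y and Piguet~\cite{ABHP} obtained the same for degenerate graphs, and Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz~\cite{ABCHPT} proved Conjecture~\ref{conj:gyarfas} for large $n$ and degrees up to $cn/\log n$. The methods of~\cite{ABHP,ABCHPT} pack spanning trees into quasirandom hosts, where the order $n/\log n$ cannot be exceeded.

For larger degrees the known results concern special families. Montgomery, Pokrovskiy and Sudakov~\cite{MPS}, and later Keevash and Staden~\cite{KS}, proved Conjecture~\ref{conj:ringel} for large~$n$. Janzer and Montgomery~\cite{JM} packed the largest $cn$ trees in Conjecture~\ref{conj:gyarfas}.

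\medskip
Our first result removes the degree condition from the theorem of~\cite{BHPT} and determines the optimal host exactly.

\begin{theorem}\label{thm:exact}
For all sufficiently large $n$, every family of trees with orders at most $n$ and at most $\binom n2$ edges altogether packs into $K_{\lfloor 5n/4\rfloor}$. This is best possible, that is, $P(n,n-1)=\lfloor 5n/4\rfloor$.
\end{theorem}

The second result gives the optimal number of additional vertices per unit of maximum degree, when the degree is a small multiple of $n$.

\begin{theorem}\label{thm:linear}
There is an absolute constant $C$ such that for every $\delta\in(0,1]$ and all sufficiently large $n$,
\[
P(n,\delta n)=\big(1+\tfrac29\delta\pm C\delta^2\big)n .
\]
\end{theorem}

Letting $\delta\to0$ recovers the theorem of~\cite{BHPT}. Moreover, for $\Delta\ge2$ we have $P(n,\Delta)=(1+o(1))n$ if and only if $\Delta=o(n)$. In particular, the expected extension to $\Delta=n/2$ is false.

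The extremal example for Theorem~\ref{thm:exact} consists of stars. Our third result says that stars are asymptotically extremal for every sequence of sizes.

\begin{theorem}\label{thm:stars}
For every $\eps>0$ and all sufficiently large $n$ the following holds. If stars with $e_1,\dots,e_k$ edges pack into $K_n$, then any trees with $e_1,\dots,e_k$ edges pack into $K_{(1+\eps)n}$.
\end{theorem}

Thus the out-degrees of any tournament on $n$ vertices may serve as the sizes. The transitive and the regular tournaments give asymptotic forms of Conjectures~\ref{conj:gyarfas} and~\ref{conj:ringel} for arbitrary trees.

\section{Outline of the proofs}\label{sec:outline}

A host vertex has room for only boundedly many tree vertices of linear degree, so these cannot be placed at random. We therefore single out a few \emph{hubs} in each tree, whose removal leaves small \emph{branches}. In a \emph{fractional packing} the hubs are distributed integrally, while the branches have to respect the capacities of the host only in expectation. The proofs then have three parts.

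First, we show that a fractional packing can be turned into a packing at the cost of $o(n)$ vertices. For copies of a fixed graph, a statement of this kind is due to Haxell and R\"odl~\cite{HR}. We cut the trees into bounded pieces and embed nearly all of them by one hypergraph matching. The obstacle is a large codegree. If a hub of linear degree in a tree $T$ sits at $v$, then ``$T$ uses $u$'' and ``the edge $uv$ is used'' often have the same cause. These conflicts form a bipartite graph, so we can resolve them beforehand by a random matching with prescribed marginals. Large codegrees were treated through graph matchings earlier by Kahn and Kayll~\cite{KK}. We arrange the hubs so that our conflict graph has small components, which provides the independence that we need. Leftover pieces go to a reserve set, as in the correction step of~\cite{BHPT}.

Second, we construct fractional packings, one for each theorem. The constants $\frac54$ and $\frac29$ arise here.

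Third, the fractional packing for Theorem~\ref{thm:exact} has room to spare unless almost all trees are almost spanning stars. That case is solved exactly by a direct argument.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Fractional packings & Lemmas~\ref{lem:fstars}, \ref{lem:fnonext} and~\ref{lem:flinear} & Section~\ref{sec:frac}\\
Rounding & Lemma~\ref{lem:round} & Section~\ref{sec:round}\\
The extremal case & Lemma~\ref{lem:ext} & Section~\ref{sec:ext}\\
Lower bounds & Theorems~\ref{thm:exact} and~\ref{thm:linear} & Section~\ref{sec:concl}\\
\hline
\end{tabular}
\end{center}

\section{Proofs of the main theorems}\label{sec:main}

We begin with a normalisation taken from~\cite{BHPT}. An \emph{$n$-family} is a family of trees of orders at most $n$, with exactly $\binom n2$ edges, in which at most one tree has order at most $n/2$. It has at most $n+1$ members. For upper bounds on $P(n,\Delta)$ with $\Delta\ge2$ it suffices to consider $n$-families. Indeed, we may discard one-vertex trees, add single edges as new trees, and repeatedly glue two trees of order at most $n/2$ at a leaf of each.

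All trees are rooted. A set of vertices is \emph{closed} if it contains the root and the lowest common ancestor of any two of its elements. In each tree $T$ of order at most $n$ we fix a closed set $H(T)$ of at most $4n^{0.01}$ \emph{hubs} such that the components of $T-H(T)$, the \emph{branches}, have order at most $n^{0.99}$ (see Lemma~\ref{lem:cut}). A branch is rooted at its top vertex and \emph{hangs from} the parent of that vertex. Edges inside branches are \emph{inner edges}.

\begin{definition}[Fractional packing]
A \emph{fractional packing} of a family $\cT$ with \emph{classes} $1,\dots,r$ consists of real numbers $N_i>0$ and $\kappa_{ij}\ge0$ for $i,j\in[r]$, together with
\begin{itemize}
\item a partition of the set of all hubs into \emph{bins}, each assigned to a class, with at most $N_i$ bins in class $i$, and
\item for each branch $C$, a random map $\tau\colon V(C)\to[r]$. We call $\tau(y)$ the \emph{type} of $y$.
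\end{itemize}
Let $m_{ij}$ be the expected number of ordered pairs $(x,y)$ such that $xy$ is an inner edge, $\tau(x)=i$ and $\tau(y)=j$. We require the following for all $i,j\in[r]$.
\begin{enumerate}[label={\rm(F\arabic*)}]
\item\label{F1} In each tree, the expected number of vertices of type $i$ is at most $N_i$.
\item\label{F2} For each bin of class $i$, the expected number of branches that hang from it and have a root of type $j$ is at most $\kappa_{ij}N_j$.
\item\label{F3} $\kappa_{ij}+\kappa_{ji}+m_{ij}/(N_iN_j)\le1$.
\end{enumerate}
The \emph{order} of the fractional packing is $N_1+\dots+N_r$.
\end{definition}

A bin represents a host vertex, but it may contain several hubs of the same tree. Hubs have no type.

\begin{observation}\label{obs:scale}
Conditions \ref{F1}--\ref{F3} persist if we increase the $N_i$ and keep the products $\kappa_{ij}N_j$ fixed. If \ref{F1} and \ref{F3} hold only up to a factor $\lambda\ge1$, then multiplying all $N_i$ by $\lambda$ in this way gives a fractional packing.
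\end{observation}

\begin{lemma}[Rounding Lemma]\label{lem:round}
Let $\eps>0$ and $r\in\mathbb N$, and let $n$ be sufficiently large. If a family of at most $2n$ trees of orders at most $n$ has a fractional packing of order $N\le 2n$ with at most $r$ classes, then it packs into $K_{N+\eps n}$.
\end{lemma}

Given $\beta>0$, a \emph{near-star} is a tree with a vertex of degree at least $(1-\beta)n$, its \emph{centre}. An $n$-family is \emph{$\beta$-extremal} if the degrees of the centres of its near-stars sum to at least $(\frac12-\beta)n^2$. In the next three lemmas $n$ is sufficiently large in terms of the given constants, and the number of classes is bounded independently of~$n$.

\begin{lemma}\label{lem:fstars}
Let $\eps>0$, let $(s_v)_{v\in[n]}$ be the out-degrees of a tournament, and let $T_v$ be a tree with at most $s_v$ edges. Then $(T_v)_{v\in[n]}$ has a fractional packing of order at most $(1+\eps)n$.
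\end{lemma}

\begin{lemma}\label{lem:fnonext}
For every $\beta\in(0,\frac1{10})$ there is $\eta>0$ such that every $n$-family that is not $\beta$-extremal has a fractional packing of order at most $(\frac54-\eta)n$.
\end{lemma}

\begin{lemma}\label{lem:flinear}
There are $C_0,\delta_0>0$ such that for $\delta\in(0,\delta_0)$ every $n$-family with maximum degrees at most $\delta n$ has a fractional packing of order at most $(1+\frac29\delta+C_0\delta^2)n$.
\end{lemma}

\begin{lemma}[Extremal Lemma]\label{lem:ext}
There is $\beta\in(0,\frac1{10})$ such that for sufficiently large $n$ every $\beta$-extremal $n$-family packs into $K_{\lfloor5n/4\rfloor}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Take $\beta$ from Lemma~\ref{lem:ext}, which deals with the $\beta$-extremal $n$-families. Every other $n$-family packs into $K_{(5/4-\eta/2)n}$ by Lemmas~\ref{lem:fnonext} and~\ref{lem:round}. The lower bound is proved in Section~\ref{sec:lowerexact}.
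\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Since $n\le P(n,\delta n)\le5n/4$, by choosing $C$ large we may assume that $\delta$ is below any given absolute constant. The upper bound follows from Lemma~\ref{lem:flinear} and Lemma~\ref{lem:round} with $\eps=\delta^2$. The lower bound is proved in Section~\ref{sec:lowerlinear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stars}]
Orient the packed stars away from their centres, and the other edges of $K_n$ arbitrarily. For each vertex $v$, glue the trees whose stars are centred at $v$ into one tree $T_v$ by identifying one vertex from each. Now apply Lemmas~\ref{lem:fstars} and~\ref{lem:round}, both with $\min\{\eps/2,1\}$ in place of $\eps$.
\end{proof}

\section{Notation and preliminaries}

\subsection{Basic notation}
For real $t$ we write $K_t$ for $K_{\lfloor t\rfloor}$. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$. A \emph{top-down} order of a tree lists parents before their children. An event holds \emph{with high probability} if it fails with probability at most $\exp(-n^{\Omega(1)})$. We intersect polynomially many such events without comment.

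\subsection{Trees}
\begin{lemma}\label{lem:cut}
Let $T$ be a rooted tree, let $Y\subseteq V(T)$ contain the root, and let $s\ge1$. There is a closed set $S\supseteq Y$ with $|S|\le2(|Y|+v(T)/s)$ such that all components of $T-S$ have order at most $s$. Moreover, for any closed set $S$ and any component $C$ of $T-S$, at most one vertex of $S$ has its parent in~$C$.
\end{lemma}

\begin{proof}
Repeatedly mark a lowest vertex whose current subtree has more than $s$ vertices, and delete this subtree. At most $v(T)/s$ vertices get marked. Add $Y$ and close under lowest common ancestors, which at most doubles the size. Finally, if two vertices of $S$ had parents in $C$, their lowest common ancestor would lie in~$C$.
\end{proof}

\subsection{Probabilistic tools}
Suppose that $X_1,X_2,\ldots\in[0,c]$ are revealed in turn and that their conditional expectations always sum to at most $\mu$. Freedman's inequality~\cite{Freedman} gives
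\begin{equation}\label{eq:tail}
\Prob\Big[\sum X_i\ge\mu+t\Big]\le\exp\Big(-\frac{t^2}{2c(\mu+t)}\Big).
\end{equation}
If $Y$ is a function of independent variables and the $i$th variable affects $Y$ by at most $c_i$, then McDiarmid's inequality~\cite{McD} gives
\begin{equation}\label{eq:mcd}
\Prob\big[|Y-\Exp Y|\ge t\big]\le2\exp\Big(-2t^2\Big/\sum c_i^2\Big).
\end{equation}

\subsection{Hypergraph matchings}
We use the following theorem of Ehard, Glock and Joos, stated here for indicator weight functions.

\begin{theorem}[{\cite[Theorem~1.2]{EGJ}}]\label{thm:egj}
Let $\delta\in(0,1)$, $k\ge2$ and $\eps=\delta/(50k^2)$, and let $\Delta$ be sufficiently large. Consider a $k$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\eps^2})$ edges. Given at most $\exp(\Delta^{\eps^2})$ sets $F$ of at least $\Delta^{1+\delta}$ edges each, there is a matching $\cM$ with $|\cM\cap F|=(1\pm\Delta^{-\eps})|F|/\Delta$ for each of them.
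\end{theorem}

\begin{lemma}\label{lem:match}
Fix $K\in\mathbb N$ and $\gamma\in(0,1)$. Consider at most $n^K$ non-empty hyperedges of size at most $K$, repetitions allowed, with weights $x(e)\ge0$. Suppose that all weighted degrees are at most $1$ and all weighted codegrees are at most $n^{-\gamma}$. Given at most $n^K$ sets $F$ of hyperedges with $x(F)\ge2n^\gamma$, there is a matching $\cM$ of hyperedges of positive weight with $|\cM\cap F|\ge(1-o(1))x(F)$ for each of them.
\end{lemma}

\begin{proof}
Let $\Delta=n^{K+1}$. Replace each $e$ by $\lfloor x(e)\Delta\rfloor$ copies, and pad every copy with new vertices to size $K+1$. A given set $F$ yields at least $x(F)\Delta-n^K\ge n^\gamma\Delta$ copies. Apply Theorem~\ref{thm:egj} with $\delta=\gamma/(K+1)$.
\end{proof}

\section{Constructing fractional packings}\label{sec:frac}

\subsection{Proof of Lemma~\ref{lem:fstars}}
In the upper triangle of the adjacency matrix of a complete graph, a row is a star and a diagonal is a union of paths. Zaks and Liu~\cite{ZL} used the adjacency matrix to pack stars and paths. We give each tree a fraction of a row, for the edges leaving its hubs, and a fraction of a diagonal, for its inner edges.

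Let $L$ be an integer such that $\lambda=1+1/L$ satisfies $\lambda^2\le1+\eps$. Let $T_v$ have $\theta_ve(T_v)$ branches, where $\theta_v\in[0,1]$. It then has at most $(1-\theta_v)e(T_v)$ inner edges. The number $t_v=(\lfloor L\theta_v\rfloor+1)/(L+1)$ satisfies
\[
\theta_v\le\lambda t_v\qquad\text{and}\qquad1-\theta_v\le\lambda(1-t_v).
\]
Divide $[n]$ into classes according to $t_v$ and $\lfloor Ls_v/n\rfloor$, and let $N_i$ be the size of class $i$. The hubs of $T_v$ form one bin, in the class of $v$. Add a class without bins and with $N_i=n/L$, so that $\sum N_i=\lambda n$.

Any $k$ out-degrees sum to at least $\binom k2$, so $(s_v)$ is majorised by $(n-1,\dots,0)$. By the Hardy--Littlewood--P\'olya and Birkhoff theorems it is a convex combination of permutations of this vector. Hence there is a random ordering $v_1,\dots,v_n$ in which the position $k(v)$ of $v$ satisfies $\Exp[n-k(v)]=s_v$. Compose it with a uniformly random permutation of each class. This changes the expectations by at most $n/L$, so that now
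\begin{equation}\label{eq:length}
\Exp[\lambda n-k(v)]\ge e(T_v).
\end{equation}
Put $a_k=t_{v_1}+\dots+t_{v_k}$ and $p_k=k-a_k$. Both sequences are non-decreasing. Consider the strips
\begin{align*}
R_k&=\{(x,y): a_{k-1}<x\le a_k,\ k<y\le\lambda n\},\\
D_k&=\{(x,y): p_{k-1}<y-x\le p_k,\ k<y\le\lambda n\}.
\end{align*}
They lie in the triangle $0<x<y\le\lambda n$ and are pairwise disjoint. Indeed, if $k\le l$ then points of $D_l$ have $x>a_l\ge a_k$, and if $k>l$ then points of $R_k$ have $y-x>p_k\ge p_l$.

Choose a step function $f$ from $(0,\lambda n]$ to the classes such that $f^{-1}(i)$ has measure $N_i$ and $(a_{k-1},a_k]$ is mapped to the class of $v_k$. This is possible since $t_v\le1$. We let $f$ depend only on the sequence of classes of $v_1,\dots,v_n$. Let $R_{ij}$ and $D_{ij}$ be the expected areas of $\bigcup R_k$ and $\bigcup D_k$ inside $f^{-1}(i)\times f^{-1}(j)$. The strips and their reflections in the line $x=y$ are disjoint, so
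\begin{equation}\label{eq:area}
R_{ij}+R_{ji}+D_{ij}+D_{ji}\le N_iN_j .
\end{equation}

For $v\in[n]$, let $k=k(v)$, choose $p$ uniformly in $[p_{k-1},p_k]$, and let $\nu_v(i,j)$ be the expected measure of
\[
\{y\in(k,\lambda n]: f(y-p)=i,\ f(y)=j\}.
\]
Then $\nu_v$ depends only on the class of $v$. Both its marginals are at most $N_i$ at class $i$, and by~\eqref{eq:length} its total mass is at least $e(T_v)$. Each branch of $T_v$ picks $(i,j)$ with probability proportional to $\nu_v(i,j)$. Its vertices at even distance from its root get type $j$, and the others get type $i$.

Since $T_v$ has at most $e(T_v)$ non-hubs, \ref{F1} holds. For $v$ in class $i$ we have $N_it_v\sum_{i'}\nu_v(i',j)=R_{ij}$, so \ref{F2} holds with $\kappa_{ij}=\lambda R_{ij}/(N_iN_j)$. Finally, $\sum_v(1-t_v)\nu_v(i,j)=D_{ij}$, so $m_{ij}\le\lambda(D_{ij}+D_{ji})$. By~\eqref{eq:area}, condition \ref{F3} holds up to a factor $\lambda$. Observation~\ref{obs:scale} gives a fractional packing of order $\lambda^2n$.\qed

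\subsection{Proof of Lemma~\ref{lem:fnonext}}
The \emph{load} of a set of hubs is the number of branches hanging from it, divided by $n$. Put each hub of load at least $0.45$ in a bin of its own. Group the other hubs into bins of load less than $0.9$, all but at most one of which have load at least $0.45$. Call a bin \emph{medium} if its load is at most $1-\beta$. Any other bin consists of the centre of a near-star, so those bins have total load less than $(\frac12-\beta)n$. We distinguish two cases.
\begin{enumerate}[label=(\alph*)]
\item The total load of all bins is at most $(\frac12-\frac\beta2)n$. Then we set $\theta=0$.
\item Otherwise we set $\theta=\beta^4/100$. Now the medium bins have total load at least $\beta n/2$, so their number $M$ is at least $\beta n/2$. Also, there are at most $\beta n^2/2$ inner edges.
\end{enumerate}
Each branch hanging from a medium bin is \emph{diverted} with probability $\theta$.

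Let $\zeta\ll\beta$ with $1/\zeta\in\mathbb N$. For each bin, divide its expected number of undiverted branches by $n$, and round up to a multiple $\ell\ge0.4$ of $\zeta$. Classify the bins by $\ell$ and by whether they are medium. Let class $i$ have $N_i$ bins and value $\ell_i\le1$. Put $\Lambda=\sum N_i\ell_i/n$, let $Fn^2$ be the expected number of inner edges in undiverted branches, and set
\[
E=\Lambda+F,\qquad c=1-\frac{\Lambda}{2E}\ge\frac12,\qquad x=c\Lambda .
\]
In case (a) we have $E\le\frac12+2\zeta$ and $\Lambda\le\frac12-\frac\beta3$, so $x\le\Lambda(1-\Lambda)+2\zeta\le\frac14-\frac{\beta^2}{10}$. In case (b) we have $E\le\frac12-\frac{\theta\beta}2+2\zeta$, so $x\le\frac E2\le\frac14-\frac{\theta\beta}5$. In both cases $\Lambda<\frac12$, and there are at most $\frac52\Lambda n<(1+x)n$ bins. Add a class without bins and with $\ell_i=0$ so that $\sum N_i=(1+x)n$.

An undiverted branch selects one of the distributions
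\[
i\mapsto\frac{N_i\ell_i}{\Lambda n}\qquad\text{and}\qquad i\mapsto\frac{N_i(1-\ell_i)}{(1+x-\Lambda)n},
\]
with probabilities $\Lambda-x$ and $1+x-\Lambda$, respectively. Its vertices draw their types from this distribution independently. So each vertex has type $i$ with probability $(1-c\ell_i)N_i/n$, and the undiverted branches satisfy \ref{F1}, and \ref{F2} with $\kappa_{ij}=\ell_i(1-c\ell_j)$. Since $2F(1-c)/\Lambda=2c-1$, their contribution to the left side of \ref{F3} is
\begin{multline}\label{eq:quarter}
\ell_i+\ell_j-2c\ell_i\ell_j+(2c-1)\ell_i\ell_j+\frac{2F(1-\ell_i)(1-\ell_j)}{1+x-\Lambda}\\
=1-\Big(1-\frac{2F}{1+x-\Lambda}\Big)(1-\ell_i)(1-\ell_j).
\end{multline}
This is at most $1+4\zeta$, because $2F\le1+4\zeta-2\Lambda\le(1+4\zeta)(1-\Lambda)$.

In case (b), the vertices of a diverted branch independently take a medium class $i$ with probability $N_i/M$. This affects medium classes only. It adds at most $2\theta N_i/\beta\le c\ell_iN_i$ in \ref{F1}. It adds at most $2\theta/\beta$ to $\kappa_{ij}$ and at most $4\theta/\beta^2$ to $m_{ij}/(N_iN_j)$, hence at most $8\theta/\beta^2<\beta^2/8$ in \ref{F3}. There is room for this: we have $F\le\beta/2$, and $\ell_i,\ell_j\le1-\beta/2$ for medium classes, so \eqref{eq:quarter} is at most $1-\beta^2/8$.

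By Observation~\ref{obs:scale} we obtain a fractional packing of order $(1+4\zeta)(1+x)n$. The lemma follows from the bounds on $x$.\qed

\subsection{Proof of Lemma~\ref{lem:flinear}}
Implicit constants in this proof are absolute. Let $x=2\delta/9$, and let there be $\Lambda n^2$ branches and $Fn^2$ inner edges. Then $\Lambda\le\frac12$ and $\Lambda+F=\frac12-o(1)$. Loads are defined as in the previous proof.

\smallskip\noindent\emph{Bins.}
Partition the hubs of each tree into at most $2/\delta+1$ \emph{units} of load at most $\delta$. The \emph{size} of a unit is its load rounded up to a positive multiple of $\delta/\lceil\delta^{-2}\rceil$. Let $\mu$ be the sum of all sizes divided by $(1+x)n$, so that
\[
\mu=\Lambda-\Lambda x+O(\delta^2).
\]
For each size $d$ that occurs, let the units of size $d$ have total size $\mu\nu_d$, and write $\mu/d=k+a$ with $k\in\mathbb Z$ and $0\le a<1$. Create a \emph{light} class with $(N_i,\ell_i)=((1-a)\nu_d,kd)$ and, if $a>0$, a \emph{heavy} class with $(N_i,\ell_i)=(a\nu_d,(k+1)d)$. Then $\sum N_i=(1+x)n$. We say that a function on the classes \emph{has mean $t$} if, for every $d$, its $N_i$-weighted average over the classes of $d$ is $t$. Thus $\ell$ has mean $\mu$.

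A unit of size $d$ joins class $i$ of this size with probability $N_i\ell_i/(\mu\nu_d)$. Different trees choose independently, and the coupling inside a tree is specified below. In class $i$ we put $\ell_i/d$ units into each bin. With high probability this needs at most $N_i+o(n)$ bins, which is enough by Observation~\ref{obs:scale}.

\smallskip\noindent\emph{An identity.}
The trees should avoid the heavy classes slightly. We claim that there are numbers $0\le z_i=O(\delta)$ with mean $x$ such that
\[
\sigma_i:=(1+\Lambda)x-(\ell_i-\mu)+(1-\Lambda)z_i\ge0 .
\]
Indeed, start with $z_i=0$ on the light class and $z_i=\max\{0,(1-a)d-(1+\Lambda)x\}/(1-\Lambda)$ on the heavy class. The weighted average is at most $x$, because
\[
a(1-a)\delta\le\tfrac12(1+3a)x\le\big(a(1+\Lambda)+1-\Lambda\big)x .
\]
Here the first inequality is $(3a-1)^2\ge0$, and the second follows from $\Lambda\le\frac12$. Adding a constant on the classes of $d$ raises the average to $x$.

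Let $q_i=(1-z_i)/(1-x^2)$ and $\psi_i=\sigma_i-2x$. Then $\sum N_iq_i=n$, and $\psi$ is $O(\delta)$ and has mean~$0$. Expanding to first order gives $\ell_iq_j+\ell_jq_i+2Fq_iq_j=1+2x-\sigma_i-\sigma_j+O(\delta^2)$, and therefore
\begin{equation}\label{eq:rankone}
\ell_iq_j+\ell_jq_i+2Fq_iq_j-\frac{\psi_i\psi_j}{2x}=1-\frac{\sigma_i\sigma_j}{2x}+O(\delta^2)\le1+O(\delta^2).
\end{equation}
We shall choose types so that \ref{F1} holds up to a factor $1+O(\delta^2)$ and the left sides of \ref{F3} and~\eqref{eq:rankone} agree up to $o(1)$. Observation~\ref{obs:scale} then finishes the proof.

\smallskip\noindent\emph{Types if $\Lambda\le\frac14$.}
Here $F\ge\frac15$, so
\[
p_{ij}=\frac{N_iN_j}{n^2}\Big(q_iq_j-\frac{\psi_i\psi_j}{4xF}\Big)
\]
is a symmetric probability distribution with marginals $N_iq_i/n$. Type each branch top-down by the stationary Markov chain in which a parent and its child have joint distribution $p$. Then $m_{ij}=2Fn^2p_{ij}$, we can take $\kappa_{ij}=\ell_iq_j$, and the count in \ref{F1} is at most $q_iN_i$, as required.

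\smallskip\noindent\emph{Types if $\Lambda>\frac14$.}
Here all $\ell_i\ge\frac15$, so $\chi_i=\psi_i/(4x\ell_i)=O(1)$. For a unit $U$ in class $i$ write $\chi(U)=\chi_i$. Since $\psi$ has mean $0$, we have $\Exp\chi(U)=0$. We couple the choices inside each tree $T$ so that always
\begin{equation}\label{eq:balance}
\sum_{U\subseteq H(T)}\operatorname{load}(U)\chi(U)=O(\delta).
\end{equation}
To do so, view the sum as an affine function of the indicator vector of the heavy choices. Its zero set in the unit cube is a polytope that contains the vector of probabilities, and each vertex of this polytope has at most one fractional coordinate. Take a random vertex with the correct expectation and round that coordinate at random.

Let the roots of the branches hanging from $U$ have $c(U)$ children in total. By~\eqref{eq:mcd}, with high probability $\sum_Uc(U)\chi(U)=o(n^2)$. Fix choices for which this and the bound on the number of bins hold.

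The root of a branch hanging from $U$ gets type $j$ with probability $(q_j-\chi(U)\psi_j)N_j/n$. Every other vertex independently gets type $j$ with probability $q_jN_j/n$. We can take $\kappa_{ij}=\ell_iq_j-\psi_i\psi_j/(4x)$, and we have $m_{ij}/(N_iN_j)=2Fq_iq_j+o(1)$. By~\eqref{eq:balance}, the count in \ref{F1} is at most $(q_i+O(\delta^2))N_i$.\qed

\section{Proof of the Rounding Lemma (Lemma~\ref{lem:round})}\label{sec:round}

\subsection{Constants}
We may assume $\eps\le1$. Let
\[
\frac1n\ll\frac1D\ll\zeta\ll\alpha\ll\rho=\frac{\eps}{5r}\qquad\text{and}\qquad b=n^{0.03}.
\]
Implicit constants in this section may depend on everything except $n$. In the host graph choose disjoint sets $V_i$ of size $\lceil N_i+\eps n/(2r)\rceil$, one for each class, and a reserve $W$ of size $\lfloor\eps n/3\rfloor$. Let $V=\bigcup V_i$. We have $N_i\le(1-\rho)|V_i|$ and $|V_i|\ge\rho n$.

\subsection{Preparing the trees}
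Sample $\tau$ independently for all branches. By~\eqref{eq:tail} we can fix an outcome in which the counts in \ref{F1} and \ref{F2} exceed their expectations by at most $\alpha n$, and those defining the $m_{ij}$ by at most $\alpha n^2$.

By Lemma~\ref{lem:cut}, each tree $T$ has a closed set of at most $3n/D$ \emph{anchors} that contains the hubs and their parents, and whose removal leaves \emph{pieces} of order at most $D$. A piece is \emph{attached} to the parent of its root, its \emph{upper anchor}, and to at most one \emph{lower anchor}. A lower anchor is never a hub.

The \emph{skeleton} of $T$ is the tree on the anchors in which each anchor other than the root is joined to its nearest anchor ancestor. It contains all edges of $T$ between anchors, and one further edge for each piece with a lower anchor. Let $a(x)$ be one more than the number of children of $x$ in the skeleton. Then $a(x)\le3n/D$, and the sum of $a(x)$ over all anchors of all trees is at most $12n^2/D$.

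\subsection{Placing the hubs}
\begin{claim}\label{cl:hubs}
We can partition the family into \emph{groups} of at most $3b$ trees, partition $V$ into \emph{blocks} of at most $3b$ vertices, and give each group its own block, so that the following holds. Write $B_T$ for the block of the group of $T$. There is a packing $\varphi$ of the forests $T[H(T)]$ with $\varphi(H(T))\subseteq B_T$ such that, for all $v\in V_i$ and all $j$, the hubs at $v$ satisfy $\sum a(h)\le5\alpha n$ and carry at most $\kappa_{ij}N_j+5\alpha n$ branches with a root of type $j$.
\end{claim}

\begin{proof}
Split bins until each has $\sum a(h)\le\alpha n$. This can be done with at most $24n/(\alpha D)\le\alpha n$ additional bins. Let $w(h)\in\mathbb R^{r+1}$ list the numbers of branches hanging from $h$ with roots of each type, followed by $a(h)$. By \ref{F2} and \ref{F3}, the norms $\|w(h)\|_1$ in a bin sum to at most $3n$.

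The \emph{weight} of $h$ is $\omega(h)=\min\{1,\|w(h)\|_1/(\zeta n)\}$. Its \emph{kind} $k(h)$ is the vector $w(h)/\omega(h)$ with all coordinates rounded up to multiples of $\alpha\zeta n$. Coordinatewise,
\begin{equation}\label{eq:kind}
w(h)\le\omega(h)k(h)\le w(h)+\alpha\|w(h)\|_1 .
\end{equation}
A kind is \emph{small} if its coordinates are at most $2\zeta n$. There are at most $(3/\alpha)^{r+1}$ small kinds, and hubs of other kinds have weight $1$. The \emph{profile} of a bin records its class and, for each kind, a \emph{quota}: the total weight of its hubs of this kind, rounded up to an integer. There are $R=O(1)$ profiles. Let $n_\pi$ bins have profile $\pi$, and give each hub the profile of its bin.

Assign the trees independently and uniformly to $g=\lceil n/b\rceil$ groups. The hubs of one tree have total weight at most $2/\zeta$. By~\eqref{eq:tail} we may assume that each group has at most $3b$ trees, and that its hubs of profile $\pi$ and of a kind with quota $c$ have total weight at most $cn_\pi/g+b^{2/3}$. The block of a group gets $\lceil n_\pi/g+\alpha b/R\rceil$ vertices for each profile $\pi$, taken from the set $V_i$ of its class. Each block has at most $3b$ vertices, and together they need at most $N_i+3\alpha n\le|V_i|$ vertices of $V_i$. The other vertices of $V$ become singleton blocks.

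Place the hubs of a group tree by tree, top-down. A hub $h$ goes to a vertex of its profile in the block. We exclude the vertices that
\begin{itemize}
\item have already reached their quota for the kind of $h$,
\item host another hub of the same tree,
\item lie in at least $b^{2/3}$ used edges, or
\item are joined by a used edge to the image of the parent of $h$, if that parent is a hub.
\end{itemize}
The first rule excludes at most $n_\pi/g+b^{2/3}$ vertices. A tree has at most $4b^{1/3}$ hubs, so the block contains at most $12b^{4/3}$ used edges, and no vertex lies in more than $b^{2/3}+4b^{1/3}$ of them. Hence the other rules exclude $O(b^{2/3})$ vertices, and a choice is always available.

Compare a vertex $v$ with any bin of the same profile. For a small kind, the weight at $v$ exceeds that in the bin by less than $2$. For other kinds it does not exceed it. By~\eqref{eq:kind}, each coordinate of $\sum w(h)$ at $v$ exceeds that of the bin by at most $3\alpha n+4\zeta n(3/\alpha)^{r+1}\le4\alpha n$.
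\end{proof}

\subsection{Placing the other anchors}
We extend $\varphi$ to a packing of the skeletons, tree by tree and top-down. A non-hub anchor $x$ of $T$ has at most two skeleton neighbours that are already placed: its skeleton parent and, by Lemma~\ref{lem:cut}, at most one hub child. Choose $\varphi(x)$ uniformly in $V_{\tau(x)}$, excluding
\begin{enumerate}[label=(\roman*)]
\item images of anchors of $T$, the block $B_T$, and the block hosting the skeleton parent of $x$,
\item vertices joined by an embedded skeleton edge to the image of a placed skeleton neighbour of $x$,
\item vertices whose anchors already have $\sum a\ge\alpha n$, and
\item\label{rule:group} blocks in which the non-hub anchors from the group of $T$ already have degree sum at least $n^{0.99}$, with degrees taken in the original trees.
\end{enumerate}
Every vertex retains $\sum a\le5\alpha n$, so it lies in at most $5\alpha n$ skeleton edges. Rule~\ref{rule:group} excludes $O(b^2n^{0.01})$ vertices. In total at most $12\alpha n$ vertices are excluded. So, whatever happened before, any given vertex is chosen with probability at most $(1+\sqrt\alpha)/|V_{\tau(x)}|$.

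Let $m'_{ij}$ count the edges from non-hub anchors of type $i$ to piece vertices of type $j$. These are inner edges, and each anchor lies in at most $n^{0.99}$ of them. By~\eqref{eq:tail} we can fix $\varphi$ such that, for all $v\in V_i$ and all $j$, the non-hub anchors at $v$ have at most
\begin{equation}\label{eq:anchorload}
(1+\sqrt\alpha)m'_{ij}/|V_i|+\alpha n
\end{equation}
neighbours of type $j$ in pieces. Together with Claim~\ref{cl:hubs} and the edge-disjointness of the skeletons, this gives the following for $t\in\{0,1,2\}$:
\begin{equation}\label{eq:attach}
\text{only $O(n^{2-t})$ pieces are attached at each of $t$ given host vertices.}
\end{equation}

\subsection{Random embeddings of the pieces}
For a piece $C$ of $T$ we define a random embedding $\psi$ top-down. Choose $\psi(y)$ uniformly in $V_{\tau(y)}$, excluding
\begin{itemize}
\item images of anchors of $T$,
\item $B_T$ and the blocks hosting an anchor attached to $C$ or an earlier vertex of $C$, and
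\item vertices joined by a skeleton edge to the image of one of the at most two placed neighbours of $y$.
\end{itemize}
Again each choice has conditional probability at most $(1+\sqrt\alpha)/|V_{\tau(y)}|$.

A \emph{slot} is a pair $(T,u)$ with $u\in V\setminus B_T$. The embedding $\psi$ \emph{uses} the slots $(T,\psi(y))$ and the images of all edges of $T$ that meet $C$. The \emph{demand} on a slot or host edge is the expected number of pieces using it. By \ref{F1}, the demand on a slot is at most $1-\rho/2$. An edge $uv$ with $u\in V_i$ and $v\in V_j$ can be used from a hub, from another anchor, or inside a piece. By Claim~\ref{cl:hubs}, \eqref{eq:anchorload} and \ref{F3}, its demand is at most
\[
(1+\sqrt\alpha)^2\Big(\frac{\kappa_{ij}N_j}{|V_j|}+\frac{\kappa_{ji}N_i}{|V_i|}+\frac{m_{ij}}{|V_i||V_j|}+\frac{13\alpha}{\rho^2}\Big)\le1-\frac\rho2 .
\]

\subsection{Resolving the conflicts at the hubs}
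For each hub $h$ of $T$ and each slot $(T,u)$, create a \emph{link} joining this slot to the host edge $\varphi(h)u$. The links are the edges of a bipartite graph $\Gamma$, between slots and host edges, of maximum degree at most $6b$.

Slots, links, and host edges between distinct blocks are called \emph{resources}. The \emph{cell} of two distinct blocks $B,B'$ consists of the host edges between them, the slots $(T,u)$ for which one of the two blocks is $B_T$ and the other contains $u$, and the links at these slots. Each cell has $O(b^3)$ resources, and $\Gamma$ has no edges between cells.

For a piece $C$ and a possible outcome $\psi$, form a hyperedge $e$ from $C$ itself and the slots and edges used by $\psi$. If the upper anchor is a hub, replace the slot of the root of $C$ and the edge to this hub by the link that joins them. Let $\mu(e)$ be the probability of $\psi$. Then $|e|\le2D+2$. The vertices of $C$ and the non-hub anchors attached to it lie in distinct blocks other than $B_T$. Therefore
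\begin{equation}\label{eq:cells}
\text{the resources of a hyperedge lie in distinct cells.}
\end{equation}

Write $p(s)=\sum_{e\ni s}\mu(e)\le1$, and give each link $s$ the value $p^*(s)=p(s)+\rho/(24b)$. By the bounds on the demands, this is a fractional matching of $\Gamma$. As $\Gamma$ is bipartite, it is a convex combination of matchings. So, independently in each cell, we can choose a random matching that contains each link $s$ with probability $p^*(s)$. A link is \emph{available} if it is chosen. A slot or host edge $s$ is \emph{available} if it meets no chosen link, which happens with some probability $p^*(s)\ge p(s)+\rho/4$. Define
\[
\bar x(e)=\mu(e)\Big/\prod_{\text{resources }s\in e}p^*(s),
\]
and let $x(e)=\bar x(e)$ if all resources of $e$ are available, and $x(e)=0$ otherwise. Note that $\bar x(e)=O(b\mu(e))$, and that $\bar x(e)=O(\mu(e))$ if $e$ contains no link.

\begin{claim}\label{cl:codeg}
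Let $s$ be a piece or a resource, and let $Q$ be a cell not containing $s$. Among the hyperedges that contain $s$ and meet $Q$, those with a link have total $\bar x$-weight $O(b^4/n)$, and the others have total $\bar x$-weight $O(n^{-0.01})$.
\end{claim}

\begin{proof}
In a hyperedge without a link, the slot of the root of the piece and the edge to the upper anchor form its \emph{special pair}. Fix $s'\in Q$. We first show that the hyperedges containing $s$ and $s'$, but not as their special pair, have total $\mu$-weight $O(1/n)$. Recall that $\psi$ covers $t$ given vertices with probability $O(n^{-t})$.

If $s$ is a piece, the bound is immediate. Suppose that one of $s,s'$ is a slot $(T,u)$ or a link at this slot, so that only pieces of $T$ count. Either $\psi$ must also cover one of at most two further given vertices, which contributes $O(n\cdot n^{-2})$, or the other resource is the edge from $u$ to the lower anchor, which determines the piece and contributes $O(1/n)$. Finally, let $s,s'$ be host edges and fix three of their ends. If $t$ of these host anchors attached to the piece, then $\psi$ covers the other $3-t$. By~\eqref{eq:attach} the contribution is $O(n^{2-t}n^{t-3})$.

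Summing over $s'\in Q$ gives $\mu$-weight $O(b^3/n)$. It remains to consider special pairs. Here $s$ and $Q$ determine, up to two possibilities, the group of the tree, the image of the root of the piece, and the block of the upper anchor. This anchor is not a hub. By rule~\ref{rule:group} only $O(n^{0.99})$ pieces qualify, and each contributes $O(1/n)$.
\end{proof}

By~\eqref{eq:cells} and Claim~\ref{cl:codeg}, all $x$-codegrees are $O(n^{-0.01})$. Let $Y_s$ be the total $\bar x$-weight of the hyperedges containing $s$ in which all resources other than $s$ are available. The $x$-degree of $s$ is at most $Y_s$, with equality if $s$ is a piece. By~\eqref{eq:cells}, we have $\Exp Y_s=1$ for a piece and $\Exp Y_s=p(s)/p^*(s)\le1$ for a resource.

The cell of $s$ does not affect $Y_s$. Any other cell $Q$ affects it by at most $c_Q+c'_Q$, where $c_Q$ and $c'_Q$ are the two weights in Claim~\ref{cl:codeg}. Since $\sum c_Q=O(b)$ and $\sum c'_Q=O(1)$, we get
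\[
\sum_Q(c_Q+c'_Q)^2=O(b^5/n+n^{-0.01})=O(n^{-0.01}).
\]
By~\eqref{eq:mcd} we can fix the matchings so that $Y_s=\Exp Y_s\pm n^{-0.001}$ for all $s$.

Apply Lemma~\ref{lem:match} to $x/(1+n^{-0.001})$ with $\gamma=1/200$. We consider the set of pieces of each tree and the set of pieces attached at each host vertex. These sets have size $O(n)$. For each that has at least $\sqrt n$ elements, the hyperedges of its pieces form one of the sets $F$.

Available links are disjoint from each other and from all available slots and edges. So the resulting matching extends $\varphi$ to a packing of everything except some \emph{leftover} pieces. Each tree has $o(n)$ leftover pieces, and $o(n)$ leftover pieces are attached at each vertex of $V$.

\subsection{Embedding the leftover pieces}
Embed the leftover pieces into $W$, one after another and top-down. A vertex $y$ of $T$ has at most two placed neighbours. We avoid the vertices used by $T$, the vertices in at least $|W|/10$ used edges inside $W$, and the vertices joined by a used edge to the image of a placed neighbour of $y$. Only $o(n^2)$ edges are ever used inside $W$, so the first two rules exclude $o(n)$ vertices. A vertex of $V$ sends $o(n)$ used edges to $W$, and a vertex of $W$ sends at most $|W|/10+D$. Hence a choice is always possible, and the packing is complete.\qed

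\section{Proof of the Extremal Lemma (Lemma~\ref{lem:ext})}\label{sec:ext}

Let $1/n\ll\beta\ll\eta\ll\xi=10^{-8}$ and $N=\lfloor5n/4\rfloor$. There are $k=(\frac12\pm\beta)n$ near-stars. Each has at least $(1-2\beta)n$ leaves adjacent to its centre, and at most $2\beta n$ other edges. The remaining trees have at most $\beta n^2$ edges, so there are at most $3\beta n$ of them. Split the host into a set $A$ of $k$ vertices, one for each centre, and a set $B$ of $b=N-k=(\frac34\pm2\beta)n$ vertices.

The edges meeting $A$ are scarce, and we account for them exactly. The other large trees will cover fewer and fewer vertices of $B$, an arrangement similar in spirit to that of~\cite{JM}.

\subsection{Counting the edges at $A$}
Call a tree \emph{large} if it is not a near-star and has at least $0.72n$ edges. Let there be $j$ large trees. Extend those with fewer than $0.8n$ edges to exactly $\lceil0.8n\rceil$ edges by attaching a path. A tree with $e$ edges gains at most $(n-1-e)/3$ edges. We claim that the $m=k+j$ near-stars and large trees now have at most
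\begin{equation}\label{eq:budget}
\sum_{i=1}^m(N-i)=m\Big(N-\frac{m+1}2\Big)
\end{equation}
edges. If $m\le n/2$, this holds because $N=n+\lfloor n/4\rfloor\ge n+(m-1)/2$. Otherwise $m=n/2+s$ with $s\ge\frac12$. The trees then have at most $\frac23\binom n2+\frac13m(n-1)=m(n-1)-\frac23s(n-1)$ edges, while \eqref{eq:budget} is at least $m(n-1-s)$. The claim follows from $m\le\frac23(n-1)$.

List the large trees as $L_1,\dots,L_j$, where exactly the first $j_0$ have maximum degree greater than $\xi n$. Root each at a vertex of maximum degree. We shall embed a subtree $L'_i$, with $b-i+1$ vertices and containing the root, into $B$. The other
\[
r_i=e(L_i)-b+i\in[0.04n,0.26n]
\]
vertices go into $A$. Then $L_i$ uses exactly $r_i$ edges that meet $A$. Writing $T_a$ for the near-star with centre at $a\in A$, we obtain from~\eqref{eq:budget} that
\begin{equation}\label{eq:budget2}
\sum_{a\in A}e(T_a)+\sum_{i=1}^jr_i\le\sum_{i=1}^k(N-i)=kb+\binom k2 .
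\end{equation}

We treat one tree at a time. An edge is \emph{used} if an earlier tree occupies it, and a vertex is \emph{busy} if it lies in at least $\eta n$ used edges. Before Section~\ref{sec:leaves} we use at most $3\beta n^2$ edges, so at most $\eta n$ vertices are busy. To place a vertex \emph{greedily} in a set is to give it an image there that is not busy, is not covered by the current tree, and is joined by an unused edge to the image of its parent. Fix $z_1,\dots,z_{j_0}\in B$ and let $B'=B\setminus\{z_1,\dots,z_{j_0}\}$.

\subsection{Large trees of small maximum degree}
We first embed $L_i$ for $i=j_0+t$, where $t=1,2,\dots$. Vertices of degree greater than $10$ will never go to busy vertices. So, throughout this step, each vertex lies in at most $\eta n+\xi n+10j\le2\xi n$ used edges. Let $G$ be the graph of used edges in $B'$, so that $e(G)\le(t-1)n$. Choose $L'_i$ arbitrarily. It has $|B'|-t+1$ vertices.

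Embed all but the last $\lceil n/20\rceil$ vertices of $L'_i$ greedily and top-down into $B'$, each time choosing uniformly among the at least $n/25$ options. For $u\in B'$, let $Z_u$ be the sum of the degrees of the tree vertices mapped to $G$-neighbours of $u$. Each vertex is mapped there with conditional probability at most $p_u=25\deg_G(u)/n\le50\xi$. Hence
\[
\Exp Z_u^2\le2\xi n^2p_u+4n^2p_u^2\le202\xi n^2p_u .
\]
Call $u$ \emph{bad} if $Z_u\ge n/20$. Since $\sum p_u\le50(t-1)$, the expected number of bad vertices is at most $10^7\xi(t-1)$. Fix an outcome with at most $t-1$ bad vertices.

At least $n/2$ embedded vertices have degree at most $10$ in $L_i$ and no unembedded neighbour in $L'_i$. Let $X$ be an independent set of at least $n/4$ of them. We finish $L'_i$ by switchings in the style of Sauer and Spencer~\cite{SS}, moving only vertices of $X$.

Let $y$ be the next vertex. Its parent is not in $X$. At least $t$ vertices of $B'$ are uncovered, so one of them, say $u$, is not bad. Fewer than $n/20$ vertices of $X$ have a neighbour mapped to a $G$-neighbour of $u$, because neighbours of $X$ never move. At most $\eta n+2\xi n$ vertices of $X$ have an image that is busy or $G$-adjacent to the image of the parent of $y$. Take any other $x\in X$, move it to $u$, and put $y$ on the vacated vertex.

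Once $L'_i$ is embedded, place the rest of $L_i$ greedily in $A$. This is possible since $|A|>r_i+2\xi n+\eta n$.

\subsection{Large trees of large maximum degree}
Next we embed $L_1,\dots,L_{j_0}$ in this order. At least $\xi n/2$ children of the root of $L_i$ have subtrees of order at most $2/\xi$. Call $f=\lceil4\eta n\rceil$ of them \emph{fillers}. Their subtrees have at most $n/100$ vertices in total.

To obtain $L'_i$, delete the proper descendants of the fillers. Then repeatedly delete leaves other than the root and the fillers, until $r_i$ vertices are gone. We can ensure that no deleted vertex has more than $n/6$ children in $L_i$. Indeed, if some non-root vertex has that many children, then so does the root. In that case $L_i$ has at least $n/3$ leaves, and in the second phase we delete only leaves of $L_i$.

Map the root to $z_i$. Earlier trees used $z_i$ only for fillers, so it is not busy, and its edges to $B'\cup\{z_{i+1},\dots,z_{j_0}\}$ are unused. Embed the other non-fillers of $L'_i$ greedily into $B'$. This is possible because at least $f-j_0>2\eta n$ vertices of $B'$ stay uncovered. Exactly $f$ vertices of $B'\cup\{z_{i+1},\dots,z_{j_0}\}$ are now uncovered, and we put the fillers on them.

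A vertex of $B$ gains at most $0.26n$ edges to $A$ from one tree, and at most $2/\xi$ if it is busy. So it never has more than $0.27n$ used edges to $A$. As $|A|>0.27n+n/100+\eta n$, we can place the descendants of the fillers greedily in $A$. After that we place the other deleted vertices greedily in $A$. Their parents sit on vertices that are not busy, so $|A|>r_i+2\eta n$ suffices.

All large trees are now embedded. Each $a\in A$ lies in at most $\eta n+n/6+1\le0.17n$ used edges. The number $\lambda(a)$ of those that lead to $B$ is at most $j$.

\subsection{Small trees and near-stars}
Embed the trees with fewer than $0.72n$ edges greedily into $B$. Then, for each $a\in A$, map the centre of $T_a$ to $a$, and embed the rest of $T_a$ greedily into $B$, except for the leaves adjacent to the centre. Since $b>0.74n$ and $\lambda(a)\le j$, there is always a choice.

\subsection{The last leaves}\label{sec:leaves}
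Put a leaf of $T_a$ on every vertex of $B$ that $T_a$ does not yet cover and that is joined to $a$ by an unused edge. Now $T_a$ covers at least $b-\lambda(a)$ vertices of $B$, so at most
\[
d(a)=e(T_a)-b+\lambda(a)\in[0.24n,0.26n]
\]
of its leaves remain. Let $G_A$ be the graph of unused edges in $A$. It has minimum degree at least $0.32n$, and \eqref{eq:budget2} says that $\sum_ad(a)\le e(G_A)$.

It remains to give each $a$ its own $d(a)$ incident edges of $G_A$. By Hall's theorem it suffices to show that every $U\subseteq A$ meets at least $\sum_{a\in U}d(a)$ edges. If $|U|\le n/10$, then $U$ meets at least $|U|(0.32n-|U|/2)\ge0.27n|U|$ edges. Otherwise $U'=A\setminus U$ has at most $0.41n$ vertices, and spans at most $0.21n|U'|\le\sum_{a\in U'}d(a)$ edges. Then $U$ meets at least $e(G_A)-\sum_{a\in U'}d(a)\ge\sum_{a\in U}d(a)$ edges.\qed

\section{Concluding remarks}\label{sec:concl}

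We give the examples that complete Theorems~\ref{thm:exact} and~\ref{thm:linear}, and then say what remains open.

\subsection{The lower bound in Theorem~\ref{thm:exact}}\label{sec:lowerexact}
We count the edges at the centres of stars, as in~\cite[Section~9.2]{BHPT}. Suppose that $m=\lfloor n/2\rfloor$ stars of order $n$ pack into $K_N$. If two share a centre, then $N\ge2n-1$. Otherwise $m(n-1)\le mN-\binom{m+1}2$, and so $N\ge n+\lfloor m/2\rfloor=\lfloor5n/4\rfloor$.

\subsection{The lower bound in Theorem~\ref{thm:linear}}\label{sec:lowerlinear}
Let $\delta$ be small, let $d=1/(\lceil1/\delta\rceil+1)=\delta-O(\delta^2)$, and let $x_0=2d/9$. Let $j$ be the largest integer with
\[
t:=d\big(j(1+x_0)+\tfrac13\big)\le\tfrac12-d ,
\]
so that $t=\frac12-O(\delta)$. Consider a caterpillar of order $n$ whose spine has $1/d$ vertices, each of degree $dn\pm3\le\delta n$. Take $\lceil tn\rceil$ copies of it, and add paths of order $n$ until there are $\lfloor n/2\rfloor$ trees.

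Suppose that this family packs into a complete graph of order $(1+x)n$ with $x\le x_0$. There are at least $j(1+x)n+n/3$ spine vertices. Hence the set $A$ of the $\lfloor n/3\rfloor$ host vertices with the most spine vertices hosts at least $(j+1)|A|$ of them. Every tree covers at least $|A|-xn$ vertices of $A$, and all but two vertices of a path have degree~$2$. Summing the degrees in $A$ and dividing by $n^2$ gives
\[
\tfrac13(1+x)\ge\tfrac13(j+1)d+(1-t)\big(\tfrac13-x\big)-o(1).
\]
Since $(j+1)d-t=\frac23d-\frac12x_0+O(\delta^2)$, this yields $(4-3t)x\ge\frac59d-O(\delta^2)$. Therefore $x\ge\frac29\delta-O(\delta^2)$, as required.

\subsection{Intermediate degrees}
The ratio $(P(n,\Delta)-n)/\Delta$ is close to $\frac29$ when $\Delta/n$ is a small constant, and close to $\frac14$ when $\Delta=n-1$. We have not determined it in between. In particular, we do not know whether $P(n,\Delta)\le n+\Delta/4+o(n)$ for all $\Delta$.

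\subsection{An exact form of Theorem~\ref{thm:stars}}
Does Theorem~\ref{thm:stars} hold with $\eps=0$? A positive answer would contain Conjectures~\ref{conj:gyarfas} and~\ref{conj:ringel} for large $n$. Our method does not give it, because the Rounding Lemma needs a linear number of spare vertices.

\end{document}
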